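\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,fullpage,float,algorithm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\st}[1]{\langle #1\rangle}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ain}{in}
\DeclareMathOperator{\aout}{out}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\loss}{loss}

\title{Minimum-Cost $k$-Arc-Connected Orientation\\ in Almost-Linear Time for Every Fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
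A graph has a $k$-arc-connected orientation exactly when it is $2k$-edge-connected, and finding a cheapest one is a basic case of submodular flow. For polynomially bounded integer costs, we solve this problem in randomized $m^{1+o(1)}$ time for every fixed $k$, and more generally for $k\le\log^{1/5}m$. The best earlier bound we know for fixed $k$ dates from 1993 and is about $n^{2.5}$ on sparse graphs. The algorithm is a reduction to minimum-cost flow with two main ingredients. One is a network of near-linear size that describes all pairs joined by $k+1$ arc-disjoint paths in a $k$-arc-connected digraph. The other is a fast unbiased rounding of fractional orientations that loses no connectivity.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The submodular flow theorem of Edmonds and Giles \cite{EG77} unifies three classical parts of combinatorial optimization: network flows, matroid intersection, and connectivity by reorientation. Minimum-cost flow can now be solved in almost-linear time \cite{CKL22,BCK23}. Several graph problems of the second kind have very recently followed. Fleischmann, Li, Saranurak, and Wang \cite{FLSW26} compute a directed minimum cut by improving a random arborescence with repeated flow computations. Chandrasekaran and Sagar \cite{CS26} extend the method to partitions with many parts and obtain strength and the canonical cut hierarchy. Fleischmann, Saranurak, Wang, and Zhou \cite{FSWZ26} extend it to minimum-cost packings of trees and arborescences.

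These algorithms work with the cuts that avoid one root, and a single tree can guide the search through all of them. Problems of the third kind require connectivity from the root and towards the root in the same solution. This paper treats the main problem of that kind.

Let $G=(V,E)$ be a connected loopless multigraph with $n\ge2$ vertices and $m$ edges. A \emph{cut} is a nonempty proper subset of $V$. For a digraph $H$, let $\rho_H(Z)$ be the number of arcs entering $Z$. The digraph is \emph{$k$-arc-connected} if
\begin{equation}\label{eq:conn}
\rho_H(Z)\ge k\qquad\text{for every cut }Z.
\end{equation}
Nash-Williams \cite{NW60} proved that $G$ has such an orientation if and only if it is $2k$-edge-connected. In the \emph{minimum-cost $k$-arc-connected orientation} problem, each of the two directions of each edge has a cost, and we seek a cheapest orientation satisfying \eqref{eq:conn}. Can this be done as fast as minimum-cost flow? We show that it can, up to polylogarithmic factors, for every fixed $k$.

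\subsection{Previous Work}

Without costs, an orientation can be found in near-linear time for fixed $k$ by splitting off edges \cite{BH09}. The algorithms that handle costs go through submodular flow. We list the fastest ones we know of.

\paragraph{Strongly polynomial-time algorithms.}
Frank \cite{Fra82} gave a combinatorial polynomial-time algorithm. Gabow \cite{Gab95} obtained $O(n^2m)$ time for fixed $k$. Iwata and Kobayashi \cite{IK10} gave a simpler algorithm taking $O(k^3n^3+kn^2m)$ time.

\paragraph{Weakly polynomial-time algorithms.}
For fixed $k$ and integer costs of magnitude at most $W$, Gabow's cost-scaling algorithm \cite{Gab93} takes $O(\min\{m^{1/2},n^{2/3}\}\,nm\log(nW))$ time.

\subsection{Our Results}

We write $\log x$ for $\max\{2,\log_2x\}$, and $\tO$ hides a fixed power of the logarithm of the input size.

\begin{theorem}\label{thm:main}
Let $G$ be $2k$-edge-connected, with integer orientation costs of magnitude at most $W\ge1$, and let $\eta\in(0,1)$. A randomized algorithm finds a minimum-cost $k$-arc-connected orientation with probability at least $1-\eta$. In expectation it uses
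\[
\Gamma=(k\log m)^{O(k^4)}\log(W/\eta)
\]
minimum-cost flow computations and $\Gamma m$ further arithmetic operations. Each flow network has $\tO(km)$ arcs and integer data of magnitude $(mW/\eta)^{O(1)}$. In particular, if $k\le\log^{1/5}m$ and $W,1/\eta\le m^{O(1)}$, then the expected run-time is $m^{1+o(1)}$.
\end{theorem}

A large cost forbids a direction. The same bound therefore holds for deciding whether a mixed graph has a $k$-arc-connected orientation, for finding a cheapest one, and for making a digraph $k$-arc-connected by reversing the fewest arcs. The case $k=1$ contains the dijoin problem of Lucchesi and Younger \cite{LY78}. Our dependence on $k$ is exponential, and we leave open whether almost-linear time is possible for all $k$.

The proof rests on the next two theorems. In a $k$-arc-connected digraph $H$, a cut is \emph{tight} if exactly $k$ arcs enter it. Write $u\preceq v$ if no tight cut contains $v$ and omits $u$. For $u\ne v$, this says that there are $k+1$ arc-disjoint paths from $u$ to $v$.

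\begin{theorem}\label{thm:network}
Given a $k$-arc-connected digraph $H$ on $V$ with $m$ arcs, one can construct a digraph $\cN(H)$ of size $\tO(m)$, whose nodes include $V$, such that for $u,v\in V$,
\[
u\text{ reaches }v\text{ in }\cN(H)\quad\Longleftrightarrow\quad u\preceq v .
\]
The construction is deterministic. It uses one maximum flow of size $O(m)$ and $k^{O(1)}\tO(m)$ further time.
\end{theorem}

An \emph{$L$-orientation} of $G$ replaces each edge by $L$ arcs, each directed in either way.

\begin{theorem}\label{thm:round}
Let $L$ be a power of two and let $K$ be a $kL$-arc-connected $L$-orientation of $G$. One can sample a $k$-arc-connected orientation $H$ of $G$ with $\E[\rho_H(Z)]=\rho_K(Z)/L$ for every cut $Z$. In expectation this uses $\Gamma'=(kL\log m)^{O(k^2L^2)}$ maximum flows of size $O(Lm)$ and $\Gamma'm$ further time.
\end{theorem}

\subsection{Technical Overview and AI Disclosure}

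We maintain a $k$-arc-connected orientation $H$ and solve the relaxation that keeps \eqref{eq:conn} only for the tight cuts of $H$. By Theorem~\ref{thm:network}, this is a single flow problem. Its solution $F$ may violate other cuts, but those have slack in $H$. So for $L\ge k+1$, the fractional orientation $(1-1/L)H+F/L$ is feasible, and Theorem~\ref{thm:round} rounds it to the next $H$. The slack of $H$ on the cuts of an optimal dual solution shrinks by a factor $1-1/L$ in expectation. Once it is zero, the relaxation is exact.

\paragraph{Building the network.}
A maximal cross-free family of tight cuts forms a directed tree. We break each arc of $H$ wherever its route in this tree changes direction. After that, the connectivity can be divided by $k$ without changing $\preceq$. For connectivity one, $\preceq$ is the intersection of two reachability relations, given by the two dominator trees at a root. We show that this intersection is generated by a few relations that range trees can compress.

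\paragraph{Rounding.}
We halve the denominator repeatedly. In one halving, the vertices of odd in-degree are paired by paths, and we wish to shift a unit of in-degree along many of these paths at once. A shift helps some cuts and hurts others. If the help of all candidate paths is granted in advance, then an arborescence packing finds many shifts that can be made together. The difficulty is that these shifts may rely on help from paths that are not selected. We show that, in a random sample of paths, a few of them supply all the help that is needed. This lets us discard one helping path from every overloaded cut. An overloaded cut has boundedly many helping paths, so after boundedly many repetitions no cut is overloaded.

\paragraph{Comparison to known techniques.}
Improving a random guide by repeated flow computations is the idea of \cite{FLSW26}. Measuring its excess over many cuts at once appears in \cite{CS26}. Combining this with minimum-cost flow and isolation appears in \cite{FSWZ26}. In those papers the guide is a tree, the network comes from fundamental cycles, and rounding decomposes a multigraph into trees. Theorems~\ref{thm:network} and~\ref{thm:round} replace these last two tools.

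Exchange arcs for orientations go back to Frank \cite{Fra82}, and trees of cross-free cuts to \cite{EG77}. Our computation of the tree adapts Gabow's poset of minimum cuts \cite{Gab16}. For $k=1$, Georgiadis et al.\ \cite{GGIPU17} use the two dominator trees to compute $\preceq$ explicitly in matrix multiplication time. Pairing odd vertices is from \cite{NW60}, and unbiased shifts between two coordinates are the steps of randomized pipage rounding \cite{CCPV11}. The sampling argument is in the spirit of Clarkson \cite{Cla95}.

\paragraph{AI Disclosure.}
The proofs and text of this paper were produced by an AI system and have not been independently verified.

\subsection{Preliminaries}

Sets $X,Z$ \emph{cross} if $X\cap Z$, $X\setminus Z$, $Z\setminus X$ and $V\setminus(X\cup Z)$ are all nonempty. Let $d(A,B)$ count the arcs between disjoint sets $A,B$ in both directions. Then
\begin{equation}\label{eq:sub}
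\rho(X)+\rho(Z)=\rho(X\cap Z)+\rho(X\cup Z)+d(X\setminus Z,Z\setminus X).
\end{equation}
So if two tight cuts cross, their intersection and union are tight, and no arc joins their differences. For two orientations $F,H$ of one graph,
\begin{equation}\label{eq:mod}
\rho_F(Z)-\rho_H(Z)=\sum_{v\in Z}\bigl(\rho_F(v)-\rho_H(v)\bigr).
\end{equation}
Given a root $r$, a \emph{rooted cut} is a cut omitting $r$. We write $\chi_v$ for a unit vector. We use four known results.

\begin{lemma}[Edmonds, see {\cite[Chapter 53]{Sch03}}; Zhou {\cite[Theorem 1.1]{Zho26}}]\label{lem:arb}
Consider a rooted digraph with $N$ arcs and nonnegative arc costs. The minimum cost of $\lambda$ arc-disjoint spanning arborescences equals the minimum cost of a weighting of the arcs in $[0,1]$ under which weight at least $\lambda$ enters every rooted cut. A cheapest packing can be found, or its nonexistence reported, deterministically in $\lambda^{O(1)}\tO(N)$ time.
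\end{lemma}

Fix a reference orientation of $G$. We identify an orientation $F$ with the vector in $\{0,1\}^E$ marking the edges on which it differs from the reference. Up to an additive constant, its cost is then $c\cdot F$ for some $c\in\mathbb Z^E$.

\begin{lemma}[Edmonds and Giles \cite{EG77}]\label{lem:dual}
If $F^*$ minimizes $c\in\mathbb Z^E$ over the $k$-arc-connected orientations, then there are integers $y_Z\ge0$ with $\sum_Zy_Z\le m\|c\|_1$ such that every orientation $F$ satisfies
\[
c\cdot(F-F^*)\ge\sum_Zy_Z\bigl(\rho_F(Z)-k\bigr).
\]
\end{lemma}

Indeed, they show that the linear relaxation is integral, that it has an optimal dual solution with cross-free support, and that the rows of a cross-free family form a totally unimodular matrix (see \cite[Chapter 60]{Sch03}). A basic optimal dual solution on this support has at most $m$ nonzero entries, each an integer at most $\|c\|_1$.

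\begin{lemma}[see {\cite[Theorems 2.5 and 3.28]{Fuj05}}]\label{lem:cone}
If $F$ and $H$ are $k$-arc-connected orientations of $G$, then $(\rho_F(v)-\rho_H(v))_{v\in V}$ is a nonnegative combination of vectors $\chi_u-\chi_v$ with $u\preceq v$ in $H$.
\end{lemma}

This is the description of a tangent cone of a base polyhedron, applied to the polyhedron of feasible in-degree vectors.

A \emph{comparison relation} on $N$ objects is a Boolean combination of $O(1)$ conditions $a(\sigma)\le b(\sigma')$, where $a$ and $b$ are given integer labels. Ancestry in a tree is an example, using depth-first numbers.

\begin{lemma}[Range trees \cite{Ben80}]\label{lem:range}
In $\tO(N)$ time, a comparison relation can be written as a union of products $A_i\times B_i$ with $\sum_i(|A_i|+|B_i|)=\tO(N)$.
\end{lemma}

With one new node per product, we can thus replace the arcs of a comparison relation by $\tO(N)$ arcs and preserve reachability among the original nodes.

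\section{A tree of tight cuts and its properties}\label{sec:tree}

Let $K$ be a $\lambda$-arc-connected digraph on $V$ with $N$ arcs. In this section, tight means in-degree $\lambda$. Fix $r\in V$. A laminar family $\cL$ of rooted cuts defines a rooted tree $\tau$ on $\cL\cup\{V\}$ with $O(n)$ nodes. The \emph{home} of a vertex is the smallest member containing it. Each edge of $\tau$ splits $V$, according to homes, into two nonempty \emph{sides}. The \emph{branches} at a node $p$ are the far sides of the edges at $p$.

The \emph{torso} at $p$ is obtained from $K$ by contracting every branch at $p$. If $p$ has a parent, we call the node for that branch the \emph{outer node}, and we keep at most $\lambda+1$ arcs from each bundle of parallel arcs entering or leaving it. This truncation preserves $\min\{\rho(Z),\lambda+1\}$ for every cut $Z$ of the torso. Apart from these bundles, an arc occurs only at the lowest common ancestor of the homes of its ends, and the bundle sizes are given by subtree sums. So the torsos have total size $O(N+\lambda n)=O(N)$ and can be built in $\tO(N)$ time.

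\begin{lemma}\label{lem:tree}
In $\lambda^{O(1)}\tO(N)$ time one can compute a tree $\tau$ in which every edge has a tight side, and every tight cut that crosses no side is itself a side.
\end{lemma}

\begin{proof}
We begin with a maximal laminar family of tight rooted cuts. Take arc-disjoint spanning arborescences $T_1,\dots,T_\lambda$ from Lemma~\ref{lem:arb}. A rooted cut $Z$ is tight exactly when every $T_i[Z]$ is connected and no arc outside the $T_i$ enters $Z$.

Form an auxiliary digraph on the vertices and arcs of $K$. A vertex points to each arc that enters it and lies in no $T_i$. An arc points to its two ends and, for each $i$, to all arcs on the undirected path in $T_i$ between its ends. Call a node set \emph{closed} if no pointer leaves it, and view it as a subgraph of $K$. By the criterion above, the connected components of a closed set omitting $r$ are tight. Conversely, a tight rooted cut $Z$ together with its induced arcs is a closed set $W_Z$.

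Discard the nodes that reach $r$. Order the remaining strong components so that the union of every prefix is closed. The vertex sets of the connected components of these prefixes form a laminar family $\cL_1$ of tight cuts. Lemma~\ref{lem:range} and union--find compute it in $\lambda\tO(N)$ time.

To see that $\cL_1$ is maximal, let $Z$ be a tight rooted cut that crosses no member. Let $W$ be the first prefix with a connected component $S\supseteq Z$, and let $C$ be the strong component added last. All arcs of $T_1[S]$ lie in $W$, so the tree $T_1[Z]$ lies in $W$. It does not lie in $W\setminus C$. Hence $W_Z$ meets $C$, and so contains it. Each connected component of $W\setminus C$ inside $S$ is a proper subset of $S$, so it touches an arc of $C$ and meets $Z$. It does not contain $Z$, so it is contained in $Z$. The other vertices of $S$ are in $C$. Thus $Z=S$.

Now reverse every torso of $\cL_1$ and repeat the construction in it, with the outer node as root, or $r$ in the top torso. Add the resulting sets to $\cL_1$, omitting duplicates. A rooted cut with tight complement that crosses no member of the enlarged family is a rooted cut in one of these torsos. By maximality there, it belongs to the family.
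\end{proof}

Call a set \emph{local at $p$} if it is a union of branches at $p$ and vertices with home $p$.

\begin{lemma}\label{lem:local}
The tree of Lemma~\ref{lem:tree} has the following properties.
\begin{enumerate}[label=(\roman*)]
\item A cut crosses no side if and only if it is local at some node. So a local tight cut is a side.
\item Let $Z$ be tight with $v\in Z$ and $u\notin Z$. If a side $S$ omits $u$ and $v$, then $Z\cup S$ or $Z\setminus S$ is tight.
\item No tight cut separates two vertices with the same home.
\end{enumerate}
\end{lemma}

\begin{proof}
Every edge has a side inside a branch at $p$, so a set local at $p$ crosses no side. Conversely, a rooted cut that crosses no side is local at the smallest member of $\cL\cup\{V\}$ containing it, and so is its complement. This proves (i). In (ii), if $Z$ splits $S$, then it crosses both $S$ and $V\setminus S$, and one of these is tight. For (iii), applying (ii) to each branch at the common home would give a local tight cut separating the two vertices. That cut would be a side, which is impossible.
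\end{proof}

\section{An exchange network of near-linear size}\label{sec:network}

This section proves Theorem~\ref{thm:network}, first for $k=1$ and then by reduction to that case.

\subsection{Connectivity one}

\begin{lemma}\label{lem:one}
For a strongly connected digraph $H$ with $m$ arcs and $k=1$, the network $\cN(H)$ can be constructed in $\tO(m)$ time.
\end{lemma}

Fix a root $r$. For an arc $e$, let $X_e$ be the set of vertices that $r$ cannot reach in $H-e$, and let $Y_e$ be the set of vertices that cannot reach $r$ in $H-e$. Let $\cX$ consist of $V$ and the nonempty sets $X_e$, and define $\cY$ likewise. These sets are subtrees of the two dominator trees, so each family is laminar and can be computed in $\tO(m)$ time \cite{LT79}. For a vertex or arc $a$, let $X(a)$ and $Y(a)$ be the smallest members containing it. A set contains an arc if it contains both ends.

If $X=X_e\ne\emptyset$, then $e$ is the only arc entering $X$. We denote it by $\ain(X)$ and its head by $\en(X)$. Likewise, $\aout(Y)$ is the only arc leaving $Y\in\cY\setminus\{V\}$, and $\ex(Y)$ is its tail. The definitions give the following facts, and their mirror images for $\cY$.
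\begin{itemize}[itemsep=1pt]
\item The vertex $\en(X)$ reaches all of $X$ in $H[X]$, and $X(\en(X))=X$.
\item A path that ends in $X$ and avoids $\ain(X)$ lies in $X$.
\item If the tail of $e$ lies in $X\in\cX$, then $X_e\subsetneq X$.
\end{itemize}

\begin{lemma}\label{lem:criterion}
We have $u\preceq v$ if and only if $u$ reaches $v$ both in $H[X(v)]$ and in $H[Y(u)]$.
\end{lemma}

\begin{proof}
The relation $u\preceq v$ says that $u$ reaches $v$ in $H-e$ for every $e$. Taking $e=\ain(X(v))$ and $e=\aout(Y(u))$, when they exist, gives the two paths. Conversely, the first path avoids $e$ if $v\in X_e$, and the second avoids $e$ if $u\in Y_e$. In the remaining case there is a walk through $r$ avoiding $e$.
\end{proof}

We add $O(n)$ arcs to $H$. Let $S\ne V$ be a singleton or a member of $\cX\cup\cY$. Let $X'\in\cX$ and $Y'\in\cY$ be the smallest members properly containing $S$. If neither is $V$, $\en(X')\notin Y'$, and $\ex(Y')\notin X'$, we add a \emph{shortcut} from $\en(X')$ to $\ex(Y')$.

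\begin{lemma}\label{lem:shortcut}
Adding the shortcuts changes neither $\preceq$ nor $\cX$ nor $\cY$. Moreover, suppose that $w\in X\cap Y$, $\en(X)\notin Y$ and $\ex(Y)\notin X$. Then there is a shortcut from $\en(X')\notin Y$ to $\ex(Y')\notin X$, where $w\in X'\subseteq X$ and $w\in Y'\subseteq Y$.
\end{lemma}

\begin{proof}
For the first statement, it suffices to show that $\en(X')\preceq\ex(Y')$ for each shortcut, since then no shortcut enters a tight cut. By Lemma~\ref{lem:criterion} and symmetry, we need only find a path between them avoiding any given arc $e$ with $\ex(Y')\in X_e$. The tail of $e$ is outside $X'$, as otherwise $\ex(Y')\in X_e\subseteq X'$. So $\en(X')$ reaches all of $S$ without using $e$. Suppose that no vertex of $S$ reaches $\ex(Y')$ in $H-e$. Then $S\subseteq Y_e$, and $e$ lies in $Y'$, so $Y_e\subsetneq Y'$. The tail of $e$ is in $Y_e\setminus S$. This contradicts the choice of $Y'$.

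For the second statement, take a maximal $S\in\cX\cup\cY\cup\{\{w\}\}$ with $w\in S\subseteq X\cap Y$. It is a proper subset of $X$, so $X'\subseteq X$, and $X'\not\subseteq Y$ by maximality. If $\en(X')$ were in $Y$, some path inside $X'$ would leave $Y$, which would put $\ex(Y)$ in $X$. So $\en(X')\notin Y$. The argument for $Y'$ is symmetric.
\end{proof}

From now on $H$ includes the shortcuts. A \emph{state} is a triple $(w,X,Y)$ with $X\in\cX$, $Y\in\cY$ and $w\in X\cap Y$. Write
\[
(w,X,Y)\Rightarrow(w',X',Y')
\]
if $X\subseteq X'$, $Y\supseteq Y'$, and $w$ reaches $w'$ both in $H[X']$ and in $H[Y]$. This relation is transitive. With $\st{w}=(w,X(w),Y(w))$, Lemma~\ref{lem:criterion} says that $u\preceq v$ if and only if $\st u\Rightarrow\st v$.

\paragraph{Nodes.}
A \emph{gate} is a pair $(e,Y)$ in which $Y\in\cY$ contains the arc $e=(x,y)$. Its states are $e^-=(x,X(e),Y)$ and $e^+=(y,X(e),Y)$. The nodes of a network $\cN_0$ are the states $\st w$ and the states of the following $O(m)$ gates.
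\begin{enumerate}[label=(G\arabic*),itemsep=1pt]
\item The gate $(e,Y(e))$ for every arc $e$.
\item For $X_e\ne\emptyset$, the gate $(e,\widehat Y(e))$, where $\widehat Y(e)$ is the smallest member of $\cY$ containing $e$ and $X_e$.
\item For each arc $g$ with $Y(g)\ne V$, consider the sets $Y_e\subsetneq Y(g)$ that contain the head of $g$ and satisfy $\ex(Y(g))\in X_e$. If there are any, take the smallest and include the gate $(e,Y(g))$.
\end{enumerate}
Shortcuts and the first two kinds of gates are found by lowest common ancestor queries. In (G3), suppose that $Y_e$ qualifies and $Y_e\subseteq Y_{e'}\subsetneq Y(g)$. Every path from $r$ to $\ex(Y(g))$ visits $Y_{e'}$ and then leaves it, so $Y_{e'}$ qualifies too. Binary search therefore finds the gate.

\paragraph{Arcs.}
Each gate has the arc $e^-\to e^+$. We also join $\sigma=(w,X,Y)$ to $\sigma'=(w',X',Y')$ whenever $\sigma\Rightarrow\sigma'$ and one of the following holds:
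\[
\text{(a) } w=w';\qquad \text{(b) } w=\en(X(w)),\ w'\in X(w);\qquad \text{(c) } w'=\ex(Y(w')),\ w\in Y(w').
\]
These are comparison relations. This is clear for (a), and (c) mirrors (b). For (b), assume $X\subseteq X'$ and $Y\supseteq Y'$. A path in $H[X']$ always exists, so only the case $Y\ne V$ needs a test. Put $e=\aout(Y)$. Then $w$ reaches $w'$ in $H-e$, and hence in $H[Y]$, exactly when $w\in X_e$ or $w'\notin X_e$. Indeed, if $w\in X_e$, a path inside $X(w)$ avoids $e$. If $w'\notin X_e$, a path from $r$ to $w'$ avoiding $e$ passes through $w$. If neither holds, such a path would put $w'$ outside $X_e$. By Lemma~\ref{lem:range}, $\cN_0$ can be represented in size $\tO(m)$.

\begin{lemma}\label{lem:complete}
If $u$ reaches $v$ in $H[X(v)\cap Y(u)]$, then $\st u$ reaches $\st v$ in $\cN_0$.
\end{lemma}

\begin{proof}
Assume $u\ne v$. Give each arc $e$ weight $n^{|X_e|}$, and let $P$ be a lightest $u$--$v$ path in $H[X(v)\cap Y(u)]$.

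For each $X\in\cX$ that $P$ enters, consider the maximal subpath in $X$ starting at $\en(X)$. These subpaths are nested or vertex-disjoint, and we call the maximal ones \emph{$\cX$-runs}. Define \emph{$\cY$-runs} in the same way from the subpaths ending at $\ex(Y)$, for the sets $Y\in\cY$ that $P$ leaves. Directly from the definition:
\begin{quote}
$(*)$ If an arc $f$ of $P$ is in no $\cX$-run, then $X(f)$ contains all of $P$ up to $f$. If it is in no $\cY$-run, then $Y(f)$ contains all of $P$ from $f$ on.
\end{quote}

We claim that an $\cX$-run $I$ cannot share a vertex $w$ with a $\cY$-run $J$ that starts later and ends later. Suppose it does, and let $X,Y$ be their sets. The path leaves $Y$ only once, at the end of $J$, so $\en(X)\notin Y$. Similarly $\ex(Y)\notin X$. Take the shortcut from Lemma~\ref{lem:shortcut}. Its tail lies on $I$ strictly before $w$, and its head lies on $J$ strictly after $w$. It has weight one, so it gives a lighter path. This proves the claim.

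Call an arc of $P$ \emph{free} if it is in no run, and represent it by its gate (G1). The first and last arcs are free, because $P$ enters no $X$ containing $v$ and leaves no $Y$ containing $u$. Rule (a) joins them to $\st u$ and $\st v$. It remains to connect $g^+$ to $f^-$ for consecutive free arcs $g,f$. By $(*)$ we have $g^+\Rightarrow f^-$.

If $f$ directly follows $g$, rule (a) applies. Otherwise cover the subpath between them by a minimal set of runs. Successive runs in this cover share a vertex, so they alternate in type. By the claim, the cover is one $\cX$-run, one $\cY$-run, or a $\cY$-run $J$ followed by an $\cX$-run $I$. Rules (b) and (c) handle the first two cases.

In the last case, let $Y$ and $X$ be the sets of $J$ and $I$, and let $w$ be the head of $g$. The arc $e=\ain(X)$ lies in $J$ and in no $\cX$-run. The arc $e'=\aout(Y)$ lies in $I$ and in no $\cY$-run. We have $w\in Y_e$. Otherwise $w$ would reach $\ex(Y)\in X$ by a path inside $Y$ that avoids $e$. That path lies in $X$, so it weighs less than $e$ and could replace $J$.

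Suppose that some gate $(e,Y^\circ)$ has $Y^\circ\subseteq Y(g)$ and that $Y^\circ$ contains all of $P$ from $e$ on. Then $(*)$ gives $g^+\Rightarrow e^-$ and $e^+\Rightarrow f^-$. Rules (c) and (b) supply these two arcs, and we are done. We now find such a gate.

If $X\subseteq Y(g)$, use (G2). Here $\widehat Y(e)\subseteq Y(g)$. Also $\widehat Y(e)$ contains $e$, $X$, and hence $Y(e')$, so by $(*)$ it contains the rest of $P$.

If $X\not\subseteq Y(g)$, then $z=\ex(Y(g))$ lies in $X$, because $\en(X)\in Y(g)$. So $Y_e$ qualifies in (G3), and it suffices to show that it is the smallest qualifying set. Suppose that $Y_{e_0}\subsetneq Y_e$ qualifies. Then $P$ uses $e_0$ between $w$ and $e$. The sets $X_{e_0}$ and $X$ both contain $z$, so they are nested. If $X_{e_0}\supsetneq X$, then $P$ stays in $X_{e_0}$ from $e_0$ through $e$, since it cannot re-enter. This puts $e$ in an $\cX$-run, a contradiction. If $X_{e_0}\subsetneq X$, then every path from $\en(X)$ to $r$ passes through $z$ and therefore uses $e_0$. This puts the head of $e$ in $Y_{e_0}\subseteq Y_e$, again a contradiction.
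\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Every arc of $\cN_0$ respects $\Rightarrow$. It remains to cover the pairs $u\preceq v$ to which Lemma~\ref{lem:complete} does not apply.

Let $X^*(u)$ be the largest set $X(z)$ such that $\st u$ reaches $\st z$ in $\cN_0$. All these sets contain $u$, so they form a chain. Let $Y^*(v)$ be the largest set $Y(z)$ such that $\st z$ reaches $\st v$. Both are computed by a pass over the strong components of $\cN_0$. Writing $X=X(v)$ and $Y=Y(u)$, add the arc $\st u\to\st v$ whenever
\begin{equation}\label{eq:special}
u\in X\subsetneq X^*(u),\quad v\in Y\subsetneq Y^*(v),\quad X\text{ contains }\aout(Y),\quad Y\text{ contains }\ain(X).
\end{equation}
This is a comparison relation. Let $\cN(H)$ be the compressed network, with $\st w$ identified with $w$.

Suppose that \eqref{eq:special} holds. Then, within $H[Y]$, the vertex $u$ reaches a vertex outside $X$, and from there it reaches $\ex(Y)\in X$. So it reaches $\en(X)$ in $H[Y]$. Since $X_{\aout(Y)}\subsetneq X=X(v)$, some path from $r$ to $v$ avoids $\aout(Y)$. The part of this path from $\en(X)$ on lies in $Y$. Thus $u$ reaches $v$ in $H[Y]$, and by symmetry in $H[X]$. Hence $u\preceq v$.

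Conversely, suppose that $u\preceq v$ and there is no $u$--$v$ path in $H[X\cap Y]$. A path in $H[Y]$ must leave $X$ and return, so $Y$ contains $\ain(X)$. Let $z$ be its first vertex outside $X$. The preceding arc starts in $X$, so it can enter only members of $\cX$ contained in $X$. Hence $X(z)\supsetneq X$. Lemma~\ref{lem:complete} applies to $u$ and $z$, and gives $X^*(u)\supsetneq X$. The other conditions in \eqref{eq:special} follow by symmetry.
\end{proof}

\subsection{Dividing the connectivity by \texorpdfstring{$k$}{k}}

Let $H$ be $k$-arc-connected, with tree $\tau$ from Lemma~\ref{lem:tree}. An edge of $\tau$ is \emph{neutral} if both its sides are tight. Direct every other edge away from its tight side.

An arc of $H$ traces a path in $\tau$ from the home of its tail to the home of its head. The \emph{segments} of the arc are the maximal subpaths, with at least one edge, that use only directed edges and either follow them all (\emph{forward}) or oppose them all (\emph{backward}). A directed edge lies in exactly $k$ backward segments, and a neutral edge is traced $2k$ times. So there are $O(m+kn)=O(m)$ segments. They can be listed in $\tO(m)$ time, using pointers from each node to the nearest change of edge type above it.

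Fix a component $T$ of $\tau$ minus its neutral edges, with at least one edge. Let $H^+$ have one arc for each segment in $T$, from its first node to its last. Putting $1/k$ on the backward arcs and $1$ on the edges of $T$ gives a circulation. By integrality, a maximum flow finds a set $B$ of backward arcs that forms a circulation with the edges of $T$. Let $H'$ consist of $B$ and, for every segment in $T$, two parallel arcs joining its ends in the direction of $T$. Delete the isolated nodes from $H^+$ and $H'$.

Call a set $Z^*$ of nodes of $T$ \emph{closed} if none of the doubled arcs enters it. Then no forward arc of $H^+$ enters $Z^*$, and no backward arc leaves it. The two circulations give
\begin{equation}\label{eq:divide}
\rho_{H'}(Z^*)=\#\{\text{edges of $T$ leaving }Z^*\}-\#\{\text{edges of $T$ entering }Z^*\}=\rho_{H^+}(Z^*)/k .
\end{equation}

\begin{lemma}\label{lem:divide}
The digraph $H'$ is strongly connected. If $u,v$ have homes $p,p'$ in $T$, then $u\preceq v$ in $H$ if and only if $p\preceq p'$ in $H'$, where the latter relation refers to connectivity one.
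\end{lemma}

\begin{proof}
Map each vertex to the node of $T$ nearest its home. Every arc of $H$ becomes a walk in $H^+$, and every arc of $H^+$ lies on such a walk. So $H^+$ is strongly connected, and by \eqref{eq:divide} so is $H'$. A cut $Z^*$ with $\rho_{H'}(Z^*)=1$ is closed and has $\rho_{H^+}(Z^*)=k$. At most $k$ arcs of $H$ enter its preimage. If $Z^*$ contains $p'$ and omits $p$, this preimage is a tight cut containing $v$ and omitting $u$.

For the converse, let $Z$ be tight in $H$ with $v\in Z$ and $u\notin Z$. Then $p\ne p'$ by Lemma~\ref{lem:local}(iii). Let $\Pi=(p_0,\dots,p_s)$ be the path in $T$ from $p$ to $p'$. If an edge of $\Pi$ points towards $p$, the nodes beyond it form a closed set of in-degree one in $H'$, as required. So assume that $\Pi$ is directed towards $p'$. Let $A_l$ be the side of $p_{l-1}p_l$ containing $u$. It is tight and its complement is not. Put $A_0=\emptyset$, $A_{s+1}=V$ and $W_l=A_{l+1}\setminus A_l$.

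\emph{The shape of $Z$.} By Lemma~\ref{lem:local}(ii), we may assume that $Z$ splits no branch hanging off $\Pi$. Let $i$ be the first index with $Z\cap W_i\ne\emptyset$, and let $j$ be the last with $W_j\not\subseteq Z$. Choose $Z$ to minimize $j-i$. If $j\le i$, then $Z$ is local, so it is a side. It must be some $V\setminus A_l$, which is not tight. Thus $i<j$, and $Z$ crosses $A_l$ for $i<l\le j$.

The set $S=Z\cap A_{i+1}$ is tight and local at $p_i$, and it omits $u$ and $v$. So it is a single branch hanging off $p_i$. In the same way, $S'=V\setminus(Z\cup A_j)$ is a single branch hanging off $p_j$, and its complement is tight. For $i<l<j$, the set $(Z\cup A_l)\cap A_{l+1}$ is tight and local, and it separates $u$ from $v$. So it equals $A_l$ or $A_{l+1}$, and $Z$ does not split $W_l$.

The edge to $S$ is not neutral. Suppose it were. Exactly $k$ arcs leave each of the disjoint sets $S$ and $V\setminus A_{i+1}$, and at least $k$ leave their union. So at most $k$ arcs join them. Then
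\[
\rho_H(Z\setminus S)=\rho_H(Z)-\rho_H(S)+d(S,Z\setminus S)\le k,
\]
and $Z\setminus S$ contradicts the choice of $Z$. By symmetry, the edge to $S'$ is not neutral. So these two edges point into $p_i$ and out of $p_j$, respectively.

\emph{A tight cut of $H'$.} Give $p_l$ label $1$ if $l\ge j$, or if $i<l<j$ and $W_l\subseteq Z$. Give the other nodes of $\Pi$ label $0$. Label the subtree of $S$ by $1$ and the subtree of $S'$ by $0$. Every other node takes the label of its nearest node on $\Pi$. A vertex lies in $Z$ exactly when its home has label $1$. Let $Z^*$ be the set of nodes of $T$ with label $1$. The edges to $S$ and $S'$ leave $Z^*$, and $\Pi$ enters $Z^*$ once more than it leaves. By \eqref{eq:divide}, it remains only to show that $Z^*$ is closed.

Suppose that a segment, read in the direction of $T$, goes from label $0$ to label $1$. It must share a subpath $p_l,\dots,p_{l'}$ with $\Pi$, where $l<l'$, $p_l$ has label $0$ and $p_{l'}$ has label $1$. So $l<j$ and $l'>i$. Let $h=\max\{l,i\}+1$. By the maximality of the segment, its arc in $H$ traces no other edge of $\Pi$. The end of that arc on the side of $p_l$ is not in $S$, since otherwise the segment would start in the subtree of $S$. This end therefore lies in $A_h\setminus Z$. Likewise the other end lies in $Z\setminus A_h$. But $Z$ and $A_h$ are crossing tight cuts, so this contradicts \eqref{eq:sub}.
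\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Build $\tau$ and all the digraphs $H'$. They have total size $O(m)$, and one maximum flow finds all the sets $B$. Take the disjoint union of their networks from Lemma~\ref{lem:one}, and add a node for each one-node component. Join each vertex to its home in both directions. Vertices with the same home are related both ways by Lemma~\ref{lem:local}(iii). Vertices separated by a neutral edge are related in neither way. Lemma~\ref{lem:divide} covers all other pairs.
\end{proof}

\section{Rounding a fractional orientation}\label{sec:round}

This section proves Theorem~\ref{thm:round}. Section~\ref{sec:select} finds many shifts of in-degree that can be made together, and Section~\ref{sec:halve} applies them.

\subsection{Selecting compatible pairs}\label{sec:select}

Let $K$ be a rooted digraph with at most $N\ge4$ arcs, in which $\rho(Z)\ge\lambda\ge2$ for every rooted cut $Z$. All cuts in this subsection are rooted. We are given $t$ pairs $(u_j,v_j)$ of distinct vertices with two properties.
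\begin{enumerate}[label=(P\arabic*),itemsep=1pt]
\item Every cut separating a pair has $\rho(Z)\ge\lambda+1$.
\item We are given a $u_j$--$v_j$ path and a $v_j$--$u_j$ path for each $j$, and these $2t$ paths are arc-disjoint.
\end{enumerate}
A pair $j$ \emph{helps} $Z$ if $v_j\in Z$ and $u_j\notin Z$. It \emph{hurts} $Z$ if $u_j\in Z$ and $v_j\notin Z$. For a set $R$ of pairs, $\gain_R(Z)$ and $\loss_R(Z)$ count its members that help and hurt $Z$. To \emph{shift} pair $j$ is to reverse its $v_j$--$u_j$ path. Shifting all of $R$ changes the cut function to $\rho+\gain_R-\loss_R$.

We say that $R$ \emph{overloads} $Z$ if $\rho(Z)-\loss_R(Z)<\lambda$. By (P2), at most $\rho(Z)$ pairs are separated by $Z$. Therefore
\begin{equation}\label{eq:few}
\text{an overloaded cut is helped by at most $\lambda-1$ of the $t$ pairs.}
\end{equation}

\begin{lemma}\label{lem:select}
Let $q\ge10\lambda\lceil\log N\rceil$ be an integer. In time $q^{O(\lambda)}$ times the size of $K$, one can sample a set $R$ of pairs with $\E|R|\ge q^{-O(\lambda^2)}t$ such that, with probability at least $1-\lambda N^\lambda e^{-q}$, the set $R$ overloads no cut.
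\end{lemma}

Say that a set $S$ of pairs \emph{supports} $R$ if $\rho+\gain_S-\loss_R\ge\lambda$ on all cuts. The proof of Lemma~\ref{lem:select} has three steps.

\begin{lemma}\label{lem:support}
Given a set $S$ of pairs, one call to Lemma~\ref{lem:arb} finds $X\subseteq S$ that is supported by $S$ and has $|X|\ge|S|/(\lambda+1)$.
\end{lemma}

\begin{proof}
Shift all of $S$. For each $j\in S$, add an arc $v_j\to u_j$ of cost one, and give all other arcs cost zero. The cut function is now $\rho+\gain_S$. Lowering the weights of the new arcs to $\lambda/(\lambda+1)$ affects only cuts that separate a pair. By (P1) and (P2), each of these keeps weight at least $\rho(Z)-\rho(Z)/(\lambda+1)\ge\lambda$. So a cheapest packing of $\lambda$ arborescences omits at least $|S|/(\lambda+1)$ new arcs. Let $X$ be the corresponding pairs.
\end{proof}

Put $\Lambda=10\lambda\lceil\log N\rceil$. Call $S$ \emph{typical} if every set $R$ supported by $S$ is also supported by a subset $W(R)\subseteq S$ with $|W(R)|\le\Lambda|R|$.

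\begin{lemma}\label{lem:typical}
Let $S$ contain each member of a set $M$ of pairs independently with probability $1/(2\lambda)$. Then $S$ is typical with probability at least $1-2N^{-9}$.
\end{lemma}

\begin{proof}
For $R=\emptyset$, take $W(R)=\emptyset$. Fix $R\ne\emptyset$ and reveal $S$ gradually, letting $W$ be the set of members found so far. While $W$ does not support $R$, take a cut $Z$ witnessing this, and reveal all the unrevealed pairs that help $Z$. If none of them is in $S$, stop. In that case $\gain_S(Z)=\gain_W(Z)$, so $S$ does not support $R$.

The cut $Z$ is overloaded by $R$. By \eqref{eq:few}, each step reveals fewer than $\lambda$ pairs, and so finds a member of $S$ with probability at most $1/2$. The probability of $10|R|\lceil\log N\rceil$ such successes is at most $N^{-10|R|}$. With fewer successes, either $S$ does not support $R$, or the final $W$ is as required. Summing over all nonempty $R$ gives $(1+N^{-10})^t-1\le2N^{-9}$, since $t\le N$.
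\end{proof}

\begin{lemma}\label{lem:strip}
Given a set $M$ of pairs, $q^{\lambda+1}+1$ calls to Lemma~\ref{lem:arb} suffice to sample $M'\subseteq M$ with $\E|M'|\ge q^{-O(\lambda)}|M|$ and the following property. With probability at least $1-N^\lambda e^{-q}$, every cut overloaded by $M'$ is helped by a pair in $M\setminus M'$.
\end{lemma}

\begin{algorithm}[H]
\caption{\textsc{StripHelp}$(M)$}\label{alg:strip}
A \emph{$p$-sample} of a set contains each element independently with probability $p$.
\begin{enumerate}
\item Let $S$ be a $1/(2\lambda)$-sample of $M$, and obtain $X\subseteq S$ from Lemma~\ref{lem:support}.
\item Let $R_0$ be an $\varepsilon$-sample of $X$, where $\varepsilon=1/(8\Lambda q^{\lambda+1})$. Set $R=R_0$.
\item Perform $q$ phases, each as follows.
\begin{enumerate}
\item Run $q^\lambda$ independent tests on fresh copies of $K$. A test draws a $1/q$-sample $Q$ of $R_0$ and shifts $R\setminus Q$. It adds an arc $u_j\to v_j$ for every other $j\in S$. Such an arc costs one if $j\in R\cap Q$, and all other arcs cost zero. The test finds a cheapest packing of $\lambda$ arborescences and marks the pairs whose unit-cost arcs are used.
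\item Remove from $R$ all marked pairs, together with a fresh $1/q$-sample of $R_0$.
\end{enumerate}
\item Return $M'=R$.
\end{enumerate}
\end{algorithm}

\begin{proof}
Run Algorithm~\ref{alg:strip}. The digraph of a test has cut function $\rho+\gain_S-\loss_{R\setminus Q}$. Since $R\subseteq X$, the required packing exists.

\emph{Overloaded cuts.} Consider $U\subseteq M$ with $1\le|U|<\lambda$. Say that a set of pairs \emph{exposes} $U$ if it overloads a cut whose set of helping pairs in $M$ is exactly $U$. This property is preserved under taking supersets. It does not depend on whether the set includes members of $U$, since they do not hurt that cut. Call $U$ \emph{alive} if $U\subseteq R$ and $R$ exposes $U$. A set that is not alive never becomes alive.

Suppose that $U$ is alive at the start of a phase. Let $\pi$ be the probability that $R\setminus Q$ exposes $U$, for a fresh sample $Q$. With probability at least $\pi q^{-\lambda}$, a given test has $U\subseteq Q$ and $R\setminus Q$ exposing $U$. Fewer than $\lambda$ arcs of cost zero then enter the witnessing cut, and the unit-cost arcs entering it belong to $U$. So the test marks a member of $U$. Independently, $U$ remains exposed after the random removal in step 3(b) with probability at most $\pi$. It therefore stays alive with probability at most
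\[
(1-\pi q^{-\lambda})^{q^\lambda}\,\pi\le\pi e^{-\pi}\le e^{-1}.
\]
There are at most $N^\lambda$ sets $U$, so with the stated probability none is alive at the end. Now let $M'$ overload $Z$, and let $U$ be the set of pairs in $M$ that help $Z$. This set is nonempty because $S$ supports $M'$, and $|U|<\lambda$ by \eqref{eq:few}. It is not alive, so $U\not\subseteq M'$.

\emph{Size.} Fix a typical $S$, the set $X$, and a choice of the sets $W(\cdot)$. In a test, $W(R_0\setminus Q)$ supports $R\setminus Q$. Hence a packing exists that uses no unit-cost arcs outside this set, and the test marks at most $|W(R_0\setminus Q)\cap Q|$ pairs. Conditioned on $R_0\setminus Q$, each other member of $X$ lies in $Q$ with probability $(\varepsilon/q)/(1-\varepsilon+\varepsilon/q)\le\varepsilon$. So a test marks at most $\varepsilon\Lambda\,\E|R_0|=\varepsilon^2\Lambda|X|$ pairs in expectation. All the tests together mark at most $\varepsilon|X|/8$.

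A member of $R_0$ escapes the $q$ random removals with probability $(1-1/q)^q\ge1/4$. Thus the conditional expectation of $|M'|$ is at least $\varepsilon|X|/8$. By Lemma~\ref{lem:typical} and $\lambda\le N$, the typical samples contribute at least $|M|/(4\lambda)$ to $\E|S|$. Altogether,
\[
\E|M'|\ge\frac{\varepsilon|M|}{32\lambda(\lambda+1)}=q^{-O(\lambda)}|M|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Start with the set $M_0$ of all pairs. Apply Lemma~\ref{lem:strip} $\lambda$ times to get $M_0\supseteq M_1\supseteq\dots\supseteq M_\lambda$, and return $M_\lambda$. The bounds on time and expected size follow. Suppose that all applications succeed. A cut overloaded by $M_\lambda$ is overloaded by every $M_i$, so it is helped by a pair in each of the $\lambda$ sets $M_{i-1}\setminus M_i$. This contradicts \eqref{eq:few}.
\end{proof}

\subsection{Halving the denominator}\label{sec:halve}

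\begin{proof}[Proof of Theorem~\ref{thm:round}]
Assume $L\ge2$. Put $\lambda=kL$ and $N=Lm$. It suffices to sample a $(\lambda/2)$-arc-connected $(L/2)$-orientation whose expected in-degrees are half those of $K$. The theorem then follows from $\log_2L$ repetitions and \eqref{eq:mod}.

Call an edge of $G$ \emph{odd} if it has an odd number of arcs in each direction. Call a vertex odd if its in-degree is odd. Since $L$ is even, $\rho_K(Z)$ has the parity of the number of odd edges across $Z$, and is at least that number.

\emph{Algorithm.} Repeat the following round while some vertex is odd.

Compute $\tau$ and its torsos. The number of odd edges across any side is even and at most $\lambda$. So in each torso, every odd edge retains two opposite arcs after truncation, and every contracted node meets an even number of odd edges. The odd edges of the torso therefore contain edge-disjoint paths pairing its odd vertices. These pairs satisfy (P2). They satisfy (P1) for any root, by Lemma~\ref{lem:local}(iii).

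Choose a root in each torso and apply Lemma~\ref{lem:select} four times, each time to the output of the previous application. Use the torso and its reverse, each with both orders of the pairs. Take $q=C\lambda^2\lceil\log N\rceil$ for a large absolute constant $C$. If all four applications succeed, the surviving set $R$ satisfies
\begin{equation}\label{eq:both}
\rho(Z)-\max\{\gain_R(Z),\loss_R(Z)\}\ge\lambda
\end{equation}
for every cut $Z$ of the torso, rooted or not.

Let $b$ be the sum of $\chi_{v_j}-\chi_{u_j}$ over the surviving pairs of all torsos. With two maximum flows, look for reorientations $K^+$ and $K^-$ of $K$ that change its in-degree vector by $b$ and $-b$. If both exist and are $\lambda$-arc-connected, which Lemma~\ref{lem:arb} tests, replace $K$ by one of them chosen uniformly. Otherwise leave $K$ unchanged.

When no odd vertex remains, the odd edges decompose into cycles. Reverse one directed copy of each cycle. This changes no in-degree and makes every multiplicity even. Halve all multiplicities and return the result.

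\emph{Correctness.} The digraph $K$ is always $\lambda$-arc-connected, and its in-degree vector is a bounded martingale. So the output has the required properties once we show that the loop ends almost surely.

\emph{Run-time.} We claim that the replacement takes place whenever \eqref{eq:both} holds in every torso. Let $f(Z)=\rho_K(Z)+b(Z)$; the argument for $-b$ is the same. The function $f$ is submodular. It equals $\lambda$ on every tight side, since no side separates a pair.

Suppose that $f(Z)<\lambda$ for some cut $Z$, and choose one that crosses the fewest sides. If it crosses a side, then it crosses a tight side $A$, and
\[
f(Z\cap A)+f(Z\cup A)\le f(Z)+\lambda<2\lambda .
\]
Every side crossing $Z\cap A$ or $Z\cup A$ also crosses $Z$, and $A$ crosses neither. This contradicts the choice of $Z$. So $Z$ is local at some node, and it separates only pairs from that torso. Then \eqref{eq:both} gives $f(Z)\ge\lambda$, a contradiction. Hence $f\ge\lambda$ on all cuts. In particular $f\ge0$, which is the cut condition for the existence of $K^+$. This proves the claim.

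Let $t$ be the total number of pairs, so that there are $2t$ odd vertices. In expectation at least $\theta t$ pairs survive, where $\theta=q^{-O(\lambda^2)}$. Some application of Lemma~\ref{lem:select} fails with probability $O(n\lambda N^\lambda e^{-q})$. This is at most $\theta/2$ for large $C$, because $\log(1/\theta)=O(\lambda^2\log(CN))$. A replacement makes both ends of every surviving pair even. So each round multiplies the expected number of odd vertices by at most $1-\theta/2$, and the expected number of rounds is $O(\theta^{-1}\log n)$. A round takes two maximum flows and $q^{O(\lambda)}N$ further time.
\end{proof}

\section{Fast minimum-cost orientation}\label{sec:main}

\subsection{Algorithm}

Let $c\in\mathbb Z^E$ be the cost vector relative to the reference orientation. Put $J=\lceil2m/\eta\rceil$, draw $w$ uniformly from $\{1,\dots,J\}^E$, and set $c'=(mJ+1)c+w$. Every optimum for $c'$ is an optimum for $c$. By the isolation lemma \cite{MVV87}, the optimum for $c'$ is unique with probability at least $1-m/J\ge1-\eta/2$.

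Let $L$ be the power of two with $k<L\le2k$, and put
\[
z_{\max}=2m^3(\|c'\|_1+1),\qquad I=\lceil L\ln(2z_{\max}/\eta)\rceil .
\]

\begin{algorithm}[H]
\caption{\textsc{Orient}$(G,k,c')$}\label{alg:main}
\begin{enumerate}
\item Replace each edge by two opposite arcs. Apply Theorem~\ref{thm:round} to this $2k$-arc-connected $2$-orientation to obtain $H$.
\item Repeat $I+1$ times:
\begin{enumerate}
\item Give each arc of $H$ capacity one and cost equal to the change in $c'$ caused by reversing it. Add the reverse of $\cN(H)$, with capacities $m$ and costs zero.
\item Find an integral minimum-cost circulation. Obtain $F$ by reversing the arcs of $H$ that it uses.
\item Let $K$ be the union of $F$ and $L-1$ copies of $H$. Apply Theorem~\ref{thm:round} to $K$ to obtain the next $H$.
\end{enumerate}
\item Return the last $F$.
\end{enumerate}
\end{algorithm}

\subsection{Correctness}

Let $F^*$ be an optimum for $c'$.

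\begin{lemma}\label{lem:relax}
In every iteration, $c'\cdot F\le c'\cdot F^*$, and $\rho_F(Z)\ge k$ for every tight cut $Z$ of $H$. Moreover, $K$ is $kL$-arc-connected.
\end{lemma}

\begin{proof}
Put unit flow on the arcs where $H$ differs from $F^*$. The net outflow at $v$ is $\rho_{F^*}(v)-\rho_H(v)$. By Lemma~\ref{lem:cone} and Theorem~\ref{thm:network}, this flow can be completed to a circulation through the reverse of $\cN(H)$. An acyclic completion puts at most $m$ units on any arc. This proves the cost bound.

In the computed circulation, the flow through the reverse of $\cN(H)$ decomposes into cycles and paths from $v$ to $u$ with $u\preceq v$. So the change in in-degrees from $H$ to $F$ is a sum of vectors $\chi_u-\chi_v$ with $u\preceq v$. Each has a nonnegative sum on every tight cut, and \eqref{eq:mod} gives the second statement.

Thus $\rho_K(Z)\ge kL$ for the tight cuts of $H$. Every other cut has $\rho_K(Z)\ge(L-1)(k+1)\ge kL$.
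\end{proof}

\begin{lemma}\label{lem:converge}
If $F^*$ is the unique optimum for $c'$, then Algorithm~\ref{alg:main} returns it with probability at least $1-\eta/2$.
\end{lemma}

\begin{proof}
Every other feasible orientation costs at least one more than $F^*$. So $F^*$ is also optimal for $c'+s\chi_e$, for each $e\in E$ and $s\in\{-1,1\}$. Lemma~\ref{lem:dual} gives multipliers $y^{e,s}$ such that every orientation $F$ satisfies
\begin{equation}\label{eq:lagr}
c'\cdot(F-F^*)+s(F_e-F^*_e)\ge\sum_Zy^{e,s}_Z\bigl(\rho_F(Z)-k\bigr).
\end{equation}
Define the \emph{excess} of an orientation by
\[
z(F)=\sum_{e,s}\sum_Zy^{e,s}_Z\bigl(\rho_F(Z)-k\bigr).
\]
For a $k$-arc-connected orientation, this is an integer between $0$ and $z_{\max}$.

Consider one iteration. Summing \eqref{eq:lagr} and using Lemma~\ref{lem:relax} gives $z(F)\le2m\,c'\cdot(F-F^*)\le0$. By Theorem~\ref{thm:round}, the next orientation $H_{\mathrm{new}}$ satisfies
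\[
\E[z(H_{\mathrm{new}})\mid H,F]=\Bigl(1-\frac1L\Bigr)z(H)+\frac1L\,z(F)\le\Bigl(1-\frac1L\Bigr)z(H).
\]
After $I$ iterations the expected excess is at most $\eta/2$. So with probability at least $1-\eta/2$, the last iteration starts with $z(H)=0$.

In that event, every cut with a positive multiplier is tight in $H$. By Lemma~\ref{lem:relax}, the right side of \eqref{eq:lagr} is then nonnegative, and $c'\cdot(F-F^*)\le0$. Hence $s(F_e-F_e^*)\ge0$ for every edge and both signs, which means that $F=F^*$.
\end{proof}

\subsection{Runtime}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Isolation and Lemma~\ref{lem:converge} each fail with probability at most $\eta/2$. There are $O(k\log(mW/\eta))$ iterations. Each uses Theorem~\ref{thm:network}, one minimum-cost circulation of size $\tO(m)$, and Theorem~\ref{thm:round} with $kL\le2k^2$. This gives the stated numbers of flow computations and further operations. All costs and capacities are integers of magnitude $(mW/\eta)^{O(1)}$.

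If $W$ and $1/\eta$ are polynomially bounded and $k\le\log^{1/5}m$, then $\Gamma=m^{o(1)}$. Each flow computation then takes $m^{1+o(1)}$ time by the deterministic algorithm of \cite{BCK23}, and the final bound follows.
\end{proof}

\end{document}
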